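\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\app}{\theta_{\mathrm{app}}}

\begin{document}

\title[The Cox--Voinov law for the thin-film equation]{Slow motion of droplets and the Cox--Voinov law for the thin-film equation with small slip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study droplets governed by the thin-film equation
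\[
h_t+\big((h^3+\e^{3-n}h^n)h_{xxx}\big)_x=0,\qquad 1<n<3,
\]
with slip length $\e\ll1$ and contact angle $\alpha>0$. The Cox--Voinov law predicts that the outward speed $V$ of a contact point and the apparent contact angle $\app$ are related by
\[
\app^3=\alpha^3+3V\log(1/\e).
\]
We prove this law for the time-dependent problem. The initial droplet must have small dissipation, but it may be independent of $\e$, and its apparent angle may be far above or far below $\alpha$. We show that the solution is global, that it develops Voinov's logarithmic profile, and that its contact points follow the predicted ordinary differential equation up to an error $O(1/\log(1/\e))$, uniformly in time. The proof writes the capillary energy as a Ginzburg--Landau functional with degenerate diffusivity and estimates a weighted second variation of this energy.
\end{abstract}

\maketitle

\section{Introduction}
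The height $h(x,t)>0$ of a thin viscous droplet on a flat solid solves
\begin{equation}\label{eq:model}
h_t+\big(m(h)h_{xxx}\big)_x=0,\qquad x\in(x_-(t),x_+(t)),\quad t>0,
\end{equation}
where the mobility is
\begin{equation}\label{eq:mob}
m(h)=h^3+\e^{3-n}h^n,\qquad 1<n<3.
\end{equation}
The small parameter $\e>0$ is the slip length, and $n=2$ corresponds to Navier's slip condition. The contact points $x_\pm$ are unknown. We require that the liquid meets the solid with a given slope $\alpha>0$ and that the contact points move with the liquid:
\begin{equation}\label{eq:bc}
h=0,\qquad h_x=\mp\alpha,\qquad \dot x_\pm=\lim_{x\to x_\pm}\frac{m(h)}{h}h_{xxx}\qquad\text{at }x=x_\pm(t).
\end{equation}
The problem is completed by the initial condition
\begin{equation}\label{eq:ic}
h(\cdot,0)=h_0,\qquad \int h_0\,dx=\frac43 .
\end{equation}
The value of the mass is only a normalization, since $x,t,h,\e$ can be rescaled by a common factor. We write
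\[
a=\frac{x_+-x_-}2,\qquad x_c=\frac{x_++x_-}2,\qquad \app=\frac2{a^2},\qquad L=\log\frac1\e .
\]
Thus $\app$, the \emph{apparent contact angle}, is the slope at the edge of the parabolic cap which has the same base and mass as the droplet.

Without slip, a moving contact line would dissipate energy at an infinite rate \cite{HS}. Slip cuts off this logarithmic divergence, and viscous stresses then bend the free surface on all scales between $\e$ and the size of the droplet. Matched asymptotics across these scales, due to Voinov \cite{Vo}, Hocking \cite{Ho} and Cox \cite{Cox}, lead to the \emph{Cox--Voinov law}
\begin{equation}\label{eq:CV}
\pm3L\,\dot x_\pm=\app^3-\alpha^3+o(1)\qquad\text{as }\e\to0^+.
\end{equation}
For $\alpha=0$ this is Tanner's law \cite{Ta}. We refer to \cite{BEIMR} for the central place of \eqref{eq:CV} in the theory of wetting.

The closest rigorous results are of two kinds. For \emph{traveling waves}, where \eqref{eq:model} reduces to an ordinary differential equation, the logarithmic behavior of the cube of the slope was proved by Giacomelli, Gnann and Otto \cite{GGO} when $\alpha=0$, and by Gnann and Wisse \cite{GW} when $\alpha>0$. For the \emph{evolution problem} with $\alpha=0$, Giacomelli and Otto \cite{GO} obtained the logarithmically corrected spreading rate up to multiplicative constants, and Delgadino and Mellet \cite{DM} obtained the quasi-static approximation together with partial results towards Tanner's law. For $\alpha>0$, strong solutions are known for short times or near stationary states \cite{Kn1,Kn2,Deg}; see also \cite{GLN} for shear-thinning fluids and \cite{TC} for uniqueness classes. To the best of our knowledge, \eqref{eq:CV} has not been proved for the evolution problem. One difficulty is that it concerns solutions which remain far from equilibrium for a time of order $L$ and which contain about $L$ active length scales.

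Here we prove \eqref{eq:CV} for $\alpha>0$, for spreading as well as for receding droplets. The main assumptions are that $(h_0')^2-2h_0h_0''$ lies between two positive constants and that the dissipation $\int m(h_0)(h_0''')^2dx$ is below a threshold independent of $\e$. The initial datum need not have a Voinov profile. We show that the solution is global and moves slowly (Theorem \ref{thm:main}). We then show that \eqref{eq:CV} holds at every time $t\geq1$ with an error $O(e^{-ct}+1/L)$, and that $a(t)$ remains for all times within $O(1/L)$ of $\bar a(t/L)$, where
\begin{equation}\label{eq:ode}
3\bar a'=\Big(\frac2{\bar a^2}\Big)^3-\alpha^3,\qquad \bar a(0)=a(0)
\end{equation}
(Theorem \ref{thm:law}).

Folino, L\'opez R\'{\i}os and Plaza \cite{FLP} extended the method of Bronsard and Kohn \cite{BK} to Ginzburg--Landau energies with degenerate diffusivity. In that method, a sharp lower bound on the energy and the energy identity limit the total dissipation, and hence the speed of the layers. In mass coordinates the energy of a droplet is a functional of a similar type, see \eqref{eq:GL}, and a lower bound and the energy identity confine the base of the droplet and limit the total dissipation. To find the exact speed we must also exclude fast oscillations at the intermediate scales. We do so with an estimate, uniform in $\e$, for a weighted second variation of the energy. The weight is suggested by Voinov's observation that the cube of the slope is the natural unknown. The idea of coupling the energy with differential inequalities for the dissipation is taken from \cite{OR,OW}.

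\begin{rem}
We treat one droplet on a one-dimensional substrate, with $\alpha>0$. We make no claim on the case $\alpha=0$, or on data with large dissipation.
\end{rem}

In Section \ref{sec:energy} we pass to mass coordinates, construct local solutions and prove the energy identity. Section \ref{sec:profiles} describes droplets with small dissipation at a fixed time. Section \ref{sec:var} contains the lower bound on the energy and the estimate of the second variation. The main theorems are stated and proved in Section \ref{sec:slow}, and Section \ref{sec:concl} gives examples of initial data.

\section{An energy identity}\label{sec:energy}

\subsection{Mass coordinates}
For $y\in(-1,1)$ let $g=1-y^2$ and $s=\operatorname{artanh}y\in\R$. Then
\[
\partial_s=g\,\partial_y,\qquad dy=g\,ds,\qquad e^{-2|s|}\leq g\leq4e^{-2|s|}.
\]
We use both variables; explicit arguments, as in $\psi(0)$, refer to $s$. For a weight $\varpi$ we set $\|u\|_\varpi^2=\int_\R\varpi u^2ds$. Define $X(y,t)$ by $\int_{x_-}^{X}h\,dx=\int_{-1}^yg\,dy$, and let
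\[
\xi=X_y,\qquad w=1/\xi,\qquad f=w^{3/2}.
\]
Then $h=gw$ and $\partial_x=w\partial_y$, and \eqref{eq:model} says that $X_t$ equals the velocity $v=m(h)h_{xxx}/h$. Our main unknown is the stress
\[
P=\tfrac12h_x^2-hh_{xx},\qquad\text{which satisfies}\qquad P_x=-hh_{xxx}.
\]
From
\begin{equation}\label{eq:slope}
h_x=-2yw^2+ww_s
\end{equation}
and $hh_{xx}=w^2(h_x)_s$ we find $P=2w^4+2yw^3w_s-\frac12w^2w_s^2-w^3w_{ss}$, that is,
\begin{equation}\label{eq:ell}
Af=\tfrac32Pf^{-5/3},\qquad Af:=-f_{ss}+2yf_s+3f=-(g^2f_y)_y+3f .
\end{equation}
With $\beta=3-n\in(0,2)$, the problem becomes
\begin{equation}\label{eq:lag}
\xi_t=v_y,\qquad v=-kP_s,\qquad k=w^2\Big(1+\Big(\frac{\e}{gw}\Big)^{\beta}\Big),\qquad P|_{y=\pm1}=\frac{\alpha^2}2 .
\end{equation}

By the maximum principle on $\R$ and interpolation, if $b\geq0$ is bounded and $u\in W^{2,\infty}_{\rm loc}(\R)$ is bounded, then
\begin{equation}\label{eq:max}
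\|u\|_\infty+\|u_s\|_\infty+\|u_{ss}\|_\infty\leq C\|(A+b)u\|_\infty,
\end{equation}
where $C$ depends only on $\|b\|_\infty$. This shows that $P$ determines the shape of the droplet.

\begin{lem}\label{lem:ell}
For every positive $P\in C[-1,1]$, equation \eqref{eq:ell} has a unique solution $f$ lying between two positive constants, and $\min P\leq2f^{8/3}\leq\max P$. As $y\to\pm1$, the functions $2f^{8/3}-P$, $f_s$ and $f_{ss}$ tend to zero. The map $P\mapsto(f,f_s,f_{ss})\in C[-1,1]^3$ is smooth. This map and its first derivative are bounded in terms of $\min P$ and $\max P$.
\end{lem}

\begin{proof}
The constants defined by $2f^{8/3}=\min P$ and $2f^{8/3}=\max P$ are a subsolution and a supersolution, which gives existence. The right hand side of \eqref{eq:ell} decreases in $f$, so \eqref{eq:max} gives uniqueness and bounds on $f_s,f_{ss}$. Any limit of translates of $f$ towards $s=\pm\infty$ solves the equation with $y$ and $P$ frozen at their limits. By uniqueness for that equation, it is the constant solution. The same arguments show that $A+b$ is invertible between the spaces in question for $0\leq b\in C[-1,1]$. The implicit function theorem and \eqref{eq:max} give the remaining claims.
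\end{proof}

We shall use the notation
\begin{equation}\label{eq:notation}
\theta=\sqrt{2P},\quad\ \Theta=\theta^3,\quad\ r=\frac{\theta}{2w^2},\quad\ q=5r^2,\quad\ \mu=\frac k{3\theta},\quad\ \omega=1+\Big(\frac\e g\Big)^\beta .
\end{equation}
The function $\theta$ plays the role of a local contact angle: for a parabolic cap it is constant and equal to $\app$. Equations \eqref{eq:ell} and \eqref{eq:lag} give
\begin{equation}\label{eq:mu}
v=-\mu\Theta_s,\qquad \mu=\frac{1+(\e/h)^\beta}{6r},\qquad r^2=1+\frac{2yf_s-f_{ss}}{3f}.
\end{equation}
Differentiating \eqref{eq:ell} in $t$ and in $s$ we obtain
\begin{equation}\label{eq:lin}
(A+q)f_t=\tfrac32f^{-5/3}P_t,\qquad \cL f_s=\tfrac32f^{-5/3}P_s,\qquad \cL:=A+q+2g .
\end{equation}

\subsection{Strong solutions}
Let $\cX$ be the space of functions which vanish at $s=\pm\infty$ and have finite norm $\|u\|_\cX=\|u_s\|_\omega$. Since $\int ds/\omega<\infty$, it embeds compactly in $C[-1,1]$. Let $\cH$ be the space with norm $\|u\|_\cH^2=\int(u^2+u_s^2)\,dy$, and let $\cH'$ be its dual for the pairing $\langle\cdot,\cdot\rangle$ of $L^2(dy)$.

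\begin{defn}\label{def:sol}
A \emph{droplet} is a positive function $P\in\alpha^2/2+\cX$ such that $\varphi:=v_y$ belongs to $\cH$, where $v=-kP_s$ and $f$ is given by Lemma \ref{lem:ell}. A \emph{strong solution} on $[0,T]$ is a family of droplets such that
\[
P-\alpha^2/2\in H^1(0,T;\cX),\qquad \varphi\in L^\infty(0,T;\cH),\qquad \xi_t=\varphi .
\]
\end{defn}

A strong solution does solve \eqref{eq:model}--\eqref{eq:ic}. Indeed, $v$ is continuous in time with values in $L^2_{\rm loc}$ and bounded in $H^1(-1,1)$, so it is continuous on $[-1,1]\times[0,T]$. Set $X=X(\cdot,0)+\int_0^tv\,dt$ and $h(X,t)=gw$. Then $X_y=\xi$, $h_t+(hv)_x=0$ and $hv=m(h)h_{xxx}$. The contact points move with the boundary values of $v$, and $h_x\to\mp\alpha$ by \eqref{eq:slope} and Lemma \ref{lem:ell}. We denote the outward speeds by $V_\pm=\pm v|_{y=\pm1}=\pm\dot x_\pm$.

\begin{prop}\label{prop:local}
Fix $\e>0$ and a droplet $P_0$. There is a strong solution with initial value $P_0$ on an interval $[0,T]$, where $T>0$ depends only on $\e,n,\alpha$ and on upper bounds for $1/P_0$, $\|P_0-\alpha^2/2\|_\cX$ and $\|\varphi_0\|_\cH$. It satisfies
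\begin{equation}\label{eq:localbound}
\|\varphi(t)\|_\cH^2\leq C\big(\|\varphi_0\|_\cH^2+1\big),\qquad t\in[0,T],
\end{equation}
with $C$ depending only on $\min P_0$ and $\max P_0$. Strong solutions are unique.
\end{prop}

\begin{proof}
By \eqref{eq:lin}, $\xi_t=-\cM P_t$, where $\cM=f^{-5/3}(A+q)^{-1}f^{-5/3}$. This is a symmetric and coercive isomorphism from $\cH'$ to $\cH$, and it depends smoothly on $P\in C[-1,1]$. The equation reads
\begin{equation}\label{eq:weak}
\langle\cM P_t,\chi\rangle+\int kP_s\chi_s\,ds=0\qquad\text{for all }\chi\in\cX .
\end{equation}
By compactness, for every $\sigma>0$ we have
\begin{equation}\label{eq:ehrling}
\|u\|_\infty\leq\sigma\|u\|_\cX+C_{\sigma,\e}\|u\|_{\cH'} .
\end{equation}

We solve \eqref{eq:weak} by Galerkin's method, in subspaces containing $P_0-\alpha^2/2$. Let $p=P_t$ and $Z=\langle\cM p,p\rangle$. The choice $\chi=p$ at $t=0$ gives $Z(0)=-\langle\varphi_0,p\rangle$, and so $Z(0)\leq C\|\varphi_0\|_\cH^2$. Differentiating \eqref{eq:weak} in time and choosing $\chi=p$, we get
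\[
Z'+c\|p\|_\cX^2\leq C\|p\|_\infty\big(Z+\|P_s\|_\omega\|p\|_\cX\big)
\]
as long as $P_0/2\leq P\leq2P_0$. While in addition $Z\leq Z(0)+1$ and $\|P-P_0\|_\cX\leq1$, inequality \eqref{eq:ehrling} bounds $Z'+\frac c2\|p\|_\cX^2$ by a constant. Hence these three conditions persist for a time $T$ as in the statement. A subsequence converges weakly in $H^1(0,T;\cX)$ and uniformly on $[-1,1]\times[0,T]$, which allows us to pass to the limit in \eqref{eq:weak}. The bound on $Z$ gives \eqref{eq:localbound} for almost every $t$, and then for every $t$ by weak lower semicontinuity.

For the difference $u=P_1-P_2$ of two solutions, the choice $\chi=u$ gives
\[
\frac d{dt}\langle\cM_1u,u\rangle+c\|u\|_\cX^2\leq C\|u\|_\infty\Big(\big(\|\partial_tP_1\|_\infty+\|\partial_tP_2\|_\infty\big)\|u\|_{\cH'}+\|u\|_\cX\Big).
\]
Since $\|\partial_tP_i\|_\infty\in L^2(0,T)$, uniqueness follows from \eqref{eq:ehrling} and Gronwall's lemma.
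\end{proof}

The energy and the dissipation of a droplet are
\[
E=\frac12\int_{x_-}^{x_+}(h_x^2+\alpha^2)\,dx,\qquad \cD=\int_{x_-}^{x_+}m(h)h_{xxx}^2\,dx=\int_\R kP_s^2\,ds .
\]

\begin{lem}[energy identity]\label{lem:energy}
Every droplet satisfies
\begin{equation}\label{eq:GL}
E=\int_{-1}^1\Big[\frac29(1-y^2)^2f_y^2+W(f)\Big]dy,\qquad W(f)=\frac23f^2+\frac{\alpha^2}2f^{-2/3},
\end{equation}
and every strong solution satisfies
\begin{equation}\label{eq:EI}
E(0)-E(t)=\int_0^t\cD\,dt' .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:slope}, $\frac12h_x^2\,dx=\big[2y^2w^3-\frac23yg(w^3)_y+\frac29f_s^2\big]dy$. Integrating the middle term by parts gives \eqref{eq:GL}. Then, by \eqref{eq:ell} and \eqref{eq:lag},
\[
E'=\int\Big(\frac49f_tAf+\frac{\alpha^2}2\xi_t\Big)dy=-\int\Big(P-\frac{\alpha^2}2\Big)v_y\,dy=\int vP_s\,ds=-\cD.\qedhere
\]
\end{proof}

\section{Quasi-stationary profiles}\label{sec:profiles}
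This section concerns a single droplet; the evolution equation is not used. Let $F=-\frac32f^{5/3}\varphi$, so that $F=f_t$ along a solution, and define
\begin{equation}\label{eq:DN}
D=\int\frac{v^2}\mu\,ds=\int\mu\Theta_s^2\,ds,\qquad N=\int\theta\big(F_s^2+(3+q)F^2\big)dy .
\end{equation}
We consider droplets such that
\begin{equation}\label{eq:H}
K_1^{-1}\leq\theta\leq K_1,\qquad D\leq d^2,\qquad N\leq d^2/\e . \tag{H}
\end{equation}
From now on, the constants $c,C$ and those implicit in $\lesssim$, $\simeq$ and $O(\cdot)$ depend only on $n$, $\alpha$ and $K_1$. They do not depend on $d$ or $\e$, which are assumed small in terms of these three numbers. Under \eqref{eq:H},
\[
f\simeq r\simeq1,\qquad k\simeq\mu\simeq\omega,\qquad D\simeq\cD\simeq\|\theta_s\|_\omega^2,\qquad N\simeq\|\varphi\|_\cH^2 .
\]

For a length scale $\lambda\in[\e,1]$, let $s_\lambda\geq0$ be given by $g(s_\lambda)=\lambda$, and set
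\begin{equation}\label{eq:Lambda}
\ell=1+\log\frac\lambda\e\simeq\int_{s_\lambda}^\infty\frac{ds}\omega,\qquad
\Lambda(s)=\min\big\{(R+(|s|-s_\lambda)_+)^2,\ R^2\ell\big\}.
\end{equation}
Here $R\geq1$ is fixed so that $\nu:=2\beta+2/R<4$.

\begin{lem}\label{lem:weight}
Assume \eqref{eq:H}, and let $\varpi$ be one of the weights $1$, $\omega$, $\omega\Lambda$. Every bounded $G\in H^2_{\rm loc}(\R)$ satisfies
\begin{equation}\label{eq:weight}
\|G\|_\varpi+\|G_s\|_\varpi+\sup_\R\,\varpi^{1/2}\big(|G|+|G_s|\big)\lesssim\|\cL G\|_\varpi .
\end{equation}
In particular,
\begin{equation}\label{eq:fsmall}
\|f_s\|_\omega+\|f_s\|_\infty+\|f_{ss}\|_\infty+\|r-1\|_\infty\lesssim D^{1/2}\leq d .
\end{equation}
\end{lem}

\begin{proof}
For compactly supported $G$,
\[
\int\varpi G\,\cL G\,ds=\int\Big[\varpi G_s^2+\varpi_sGG_s+\big((3+q+g)\varpi-y\varpi_s\big)G^2\Big]ds .
\]
This form is coercive if $\varpi=1$. The other two weights satisfy $|\varpi_s|\leq\nu\varpi$, so the form is coercive for them if $\nu^2/4+\nu<3+\inf q$. When it is coercive and $\|\cL G\|_\varpi<\infty$, the Lax--Milgram lemma gives a solution $\tilde G$ of $\cL\tilde G=\cL G$ in the weighted $H^1$ space. The equation bounds $\|\tilde G_{ss}\|_\varpi$, and Sobolev's inequality gives \eqref{eq:weight} for $\tilde G$. Finally, $\tilde G=G$ by \eqref{eq:max}.

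The case $\varpi=1$, together with \eqref{eq:lin} and \eqref{eq:mu}, gives the three uniform bounds in \eqref{eq:fsmall}. Hence $q=5+O(d)$. Since $\nu^2/4+\nu<8$, the other two weights are admissible for small $d$, and the bound on $\|f_s\|_\omega$ follows.
\end{proof}

The quantity $N$ measures how far the liquid near a contact point is from moving rigidly. Below the scale $1/N$ the droplet resembles a traveling wave, in the following sense.

\begin{prop}\label{prop:inner}
Assume \eqref{eq:H} and let $\lambda\in[\e,1]$. Then
\begin{gather}
\ell\,|V_\pm|\lesssim|\Theta(\pm s_\lambda)-\alpha^3|+(\lambda N)^{1/2},\qquad |\Theta(\pm s_\lambda)-\alpha^3|\lesssim(\ell D)^{1/2},\label{eq:V}\\
\int_{|s|\geq s_\lambda}\frac{v^2}\mu\,ds\lesssim\ell\,(V_+^2+V_-^2)+\lambda N .\label{eq:Din}
\end{gather}
For $\pm s\geq s_\lambda$, the value $\Theta(s)$ lies within $C(\lambda N)^{1/2}$ of the interval with endpoints $\alpha^3$ and $\Theta(\pm s_\lambda)$. If moreover $\lambda N\leq1$, then
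\begin{equation}\label{eq:fLambda}
\|\theta_s\|_{\omega\Lambda}+\|f_s\|_{\omega\Lambda}+\|f_{ss}\|_{\omega\Lambda}\lesssim1,\qquad |f_s|+|f_{ss}|\lesssim\Lambda^{-1/2}.
\end{equation}
\end{prop}

\begin{proof}
Since $\int v_y^2\,dy\lesssim N$, we have
\begin{equation}\label{eq:rigid}
v=\pm V_\pm+O\big((Ng)^{1/2}\big)\qquad\text{for }\pm s\geq0 ,
\end{equation}
which gives \eqref{eq:Din}. Integrating $\Theta_s=-v/\mu$ from $s$ to $\pm\infty$, we get
\begin{equation}\label{eq:J}
\Theta(s)-\alpha^3=V_\pm J_\pm(s)+O\big((Ng)^{1/2}\big),\qquad J_\pm(s)=\Big|\int_s^{\pm\infty}\frac{ds'}\mu\Big| .
\end{equation}
The functions $J_\pm$ are monotone and $J_\pm(\pm s_\lambda)\simeq\ell$. This proves the first bound in \eqref{eq:V} and the claim on the range of $\Theta$. The second bound in \eqref{eq:V} is the Cauchy--Schwarz inequality. If $\lambda N\leq1$, then $\ell|V_\pm|\lesssim1$ by \eqref{eq:V}, and \eqref{eq:rigid} yields
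\[
\|\theta_s\|_{\omega\Lambda}^2\simeq\int\frac{\Lambda v^2}\omega\,ds\lesssim D+\ell^2(V_+^2+V_-^2)+N\int_{|s|\geq s_\lambda}\Lambda g\,ds\lesssim1 .
\]
The rest of \eqref{eq:fLambda} follows from \eqref{eq:lin} and Lemma \ref{lem:weight}.
\end{proof}

When $N$ is small, the traveling wave extends to the scale of the whole droplet, and the constants can be computed.

\begin{prop}[Voinov profile]\label{prop:voinov}
Assume \eqref{eq:H} and $N\leq1$. Set $\eta=|V_+|+|V_-|+N^{1/2}$ and $z=(x-x_c)/a$. Then
\begin{equation}\label{eq:static}
3LV_\pm=\app^3-\alpha^3+O(\eta),
\end{equation}
and, uniformly on $[x_-,x_+]$,
\begin{equation}\label{eq:shape}
h=\frac{1-z^2}a+O(\eta),\qquad h_x^3=-z^3\Big(\alpha^3+(\app^3-\alpha^3)\frac{\log(1+h/\e)}L\Big)+O(\eta).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:rigid}, $\|\theta_s\|_\infty\lesssim\eta$. Hence $|f_s|+|f_{ss}|+|r-1|\lesssim\eta$ by \eqref{eq:lin} and \eqref{eq:max}, and $\xi(s)=\xi(0)+O(\eta|s|)$. Since $\int\xi\,dy=2a$ and $\int|s|\,dy<\infty$, it follows that
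\begin{equation}\label{eq:macro}
\xi(0)=a+O(\eta),\qquad \theta(0)=\app+O(\eta),\qquad z=y+O(\eta).
\end{equation}
As $h=g/\xi$, this proves the first formula in \eqref{eq:shape}.

Now take $\lambda=1$. Then $\int ds/(\omega\Lambda)\lesssim1$, so \eqref{eq:fLambda}, \eqref{eq:mu} and the Cauchy--Schwarz inequality give $\int|r-1|\,ds/\omega\lesssim1$. Using $h\simeq e^{-2|s|}$, we obtain for $\pm s\geq0$
\[
J_\pm(s)=6\,\Big|\int_s^{\pm\infty}\frac{ds'}{1+(\e/h)^\beta}\Big|+O(1)=3\log\Big(1+\frac{h(s)}\e\Big)+O(1).
\]
Thus \eqref{eq:J} becomes $\Theta=\alpha^3+3V_\pm\log(1+h/\e)+O(\eta)$. At $s=0$ this is \eqref{eq:static}, by \eqref{eq:macro}. The second formula in \eqref{eq:shape} follows, because $h_x=-y\theta+O(\eta)$ by \eqref{eq:slope}.
\end{proof}

\section{Variational results on the energy}\label{sec:var}

\subsection{A lower bound}
The energy of the parabolic cap with base $2a$ is
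\[
\gamma(a)=\frac4{3a^3}+\alpha^2a .
\]
This function is strictly convex and tends to infinity as $a\to0$ and as $a\to\infty$. Its minimum point is $a_*=(2/\alpha)^{1/2}$, where $\app=\alpha$.

\begin{prop}\label{prop:lower}
Every droplet satisfies
\begin{equation}\label{eq:lower}
E\geq\gamma(a)+\frac29\int f_s^2\,dy .
\end{equation}
If \eqref{eq:H} holds, then also
\begin{equation}\label{eq:ED}
E-\gamma(a_*)\lesssim LD,\qquad V_\pm^2\lesssim\frac DL+\frac N{L^2}.
\end{equation}
\end{prop}

\begin{proof}
The function $W(f)=\frac23\xi^{-3}+\frac{\alpha^2}2\xi$ is convex in $\xi$, and the mean value of $\xi$ is $a$. So \eqref{eq:lower} follows from \eqref{eq:GL} and Jensen's inequality. Next, $\gamma(a_*)=2W(f_*)$, where the minimum point $f_*$ of $W$ is given by $2f_*^{4/3}=\alpha$. By Lemma \ref{lem:ell} and the Cauchy--Schwarz inequality,
\[
\|f-f_*\|_\infty^2\lesssim\|\theta-\alpha\|_\infty^2\lesssim LD .
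\]
Together with \eqref{eq:fsmall}, this gives the first bound in \eqref{eq:ED}. The second is \eqref{eq:V} with $\lambda=1$.
\end{proof}

\subsection{The second variation}
Without the factor $\theta$, the quantity $N$ would be a multiple of the second variation of $E$, as a functional of $\xi$, in the direction $\xi_t$. The factor $\theta$ allows us to differentiate $v=-\mu\Theta_s$ in time, rather than $v=-kP_s$. The gain is that $\mu$ stays close to the constant $1/6$ above the slip length, whereas $k$ varies with the slope. For a strong solution we set
\[
\psi=\Theta_t\in\cX,\qquad Q=\|\psi_s\|_\omega^2,\qquad Y=(N+Q)^{1/2}.
\]

\begin{prop}\label{prop:second}
Let a strong solution satisfy \eqref{eq:H} on $[0,T]$. Then $N$ agrees almost everywhere with an absolutely continuous function, and for almost every $t$,
\begin{gather}
N^2\lesssim d^2Q,\label{eq:NQ}\\
D'\leq-2N+Cd^2Y,\label{eq:Dprime}\\
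N'+cY^2\leq C(V_+^2+V_-^2).\label{eq:Nprime}
\end{gather}
\end{prop}

By weak lower semicontinuity, $N$ never exceeds its continuous representative. Upper bounds deduced from \eqref{eq:Nprime} therefore hold at every time.

\begin{proof}
Since $\psi=3\theta P_t$, equations \eqref{eq:lin} and \eqref{eq:mu} give
\begin{equation}\label{eq:F}
(A+q)F=\frac{\psi}{2\theta f^{5/3}},\qquad v_t=-\mu\psi_s+\frac{\mu_t}\mu\,v .
\end{equation}

\emph{Step 1: duality.} Multiply the first equation by $\theta F$ and integrate in $y$. This gives
\[
-\frac34\int\varphi\psi\,dy=N+\int\theta_sFF_s\,dy .
\]
The last integral is $O(dN)$, because $\int\theta_s^2\,ds\lesssim d^2$ and $\sup gF^2\lesssim N$. Hence
\begin{equation}\label{eq:dual}
N\leq-\int\varphi\psi\,dy=\int v\psi_s\,ds\lesssim(DQ)^{1/2},
\end{equation}
which proves \eqref{eq:NQ}. Choose $\lambda=\min\{1,d^2/N\}$. By \eqref{eq:H} and \eqref{eq:NQ},
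\begin{equation}\label{eq:scale}
\lambda\in[\e,1],\qquad \lambda N\leq d^2,\qquad N/\lambda\lesssim Y^2 .
\end{equation}
In particular, \eqref{eq:fLambda} holds.

\emph{Step 2: pointwise bounds.} Let $I\subset[-s_\lambda-1,s_\lambda+1]$ be a unit interval. Testing the first equation in \eqref{eq:F} with a nonnegative bump function supported in $I$, we get
\[
\inf_I|\psi|\lesssim\|F\|_{L^2(I,ds)}\lesssim(N/\lambda)^{1/2}\lesssim Y .
\]
Since $|\psi(s)-\psi(s')|^2\leq Q\,|\int_s^{s'}\omega^{-1}|$ and $\psi(\pm\infty)=0$, it follows that
\begin{equation}\label{eq:psi}
|\psi|\lesssim Y\Lambda^{1/2},\qquad |\psi|\lesssim Y\big(1+\log_+(g/\e)\big)^{1/2}\qquad\text{on }\R .
\end{equation}
The equation for $F$ gives $|F|\lesssim|\psi|+|F_s|+|F_{ss}|$. Differentiating it in $s$, we find
\[
|\cL F_s|\lesssim|\psi_s|+\big(|\theta_s|+|f_s|\big)\big(|\psi|+|F_s|+|F_{ss}|\big).
\]
By \eqref{eq:psi}, \eqref{eq:fLambda} and \eqref{eq:fsmall}, we have $\|\cL F_s\|_\omega\lesssim Y+d\sup(|F_s|+|F_{ss}|)$. This supremum is finite by Lemma \ref{lem:ell}, so it can be absorbed by means of \eqref{eq:weight}. Therefore
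\begin{equation}\label{eq:Fbound}
|F_s|+|F_{ss}|\lesssim Y,\qquad |F|\lesssim|\psi|+Y\lesssim Y\Lambda^{1/2}.
\end{equation}
Differentiating the last two formulas in \eqref{eq:mu} in time, we obtain
\begin{equation}\label{eq:mut}
\Big|\frac{\mu_t}\mu\Big|\lesssim|F_s|+|F_{ss}|+\big(|f_s|+|f_{ss}|\big)|F|+\min\Big\{1,\Big(\frac\e g\Big)^\beta\Big\}|F|\lesssim Y .
\end{equation}
Here we used \eqref{eq:fLambda} for the third term and the second bound in \eqref{eq:psi} for the fourth. Since
\[
D'=-2\int v\psi_s\,ds+\int\frac{\mu_t}\mu\,\frac{v^2}\mu\,ds ,
\]
inequalities \eqref{eq:dual} and \eqref{eq:mut} prove \eqref{eq:Dprime}.

\emph{Step 3: a commutator.} We claim that $\rho=2f^{5/3}\theta_sF_s$ belongs to $\cX$ and that
\begin{equation}\label{eq:rho}
\|\rho_s\|_\omega\lesssim dY .
\end{equation}
We first bound $v_sF_s$, where $v_s=-\frac23gf^{-5/3}F$. By \eqref{eq:Fbound} and \eqref{eq:scale},
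\[
\int_{|s|\geq s_\lambda}v_s^2F_s^2\,ds\lesssim\lambda NY^2\leq d^2Y^2 .
\]
On a unit interval $I$ as in Step 2 we have $\omega\simeq\Lambda\simeq1$, and $g$ is comparable to a constant $g_I$. Let $\tilde v$ be $v$ minus its mean over $I$. Then $\|\tilde v\|_{W^{3,\infty}(I)}\lesssim g_IY$ by \eqref{eq:Fbound}, and $g_I|F_s|\lesssim|v_s|+|v_{ss}|$. The inequalities of H\"older and Gagliardo--Nirenberg on $I$, in the variable $s$, give
\[
\|v_sF_s\|_{L^2}\lesssim g_I^{-1}\|\tilde v\|_{W^{1,3}}\|\tilde v\|_{W^{2,6}}\lesssim g_I^{-1}\|\tilde v\|_{L^2}\|\tilde v\|_{W^{3,\infty}}\lesssim Y\|v\|_{L^2}.
\]
Summing the squares over $I$, we obtain $\int_\R v_s^2F_s^2\,ds\lesssim d^2Y^2$. Hence $\tilde\rho=vF_s/\omega$ satisfies
\[
\|\tilde\rho\|_\infty\lesssim\|\tilde\rho\|_\omega+\|\tilde\rho_s\|_\omega\lesssim dY .
\]
Finally, $\rho=u\tilde\rho$ with $u=-2f^{5/3}\omega/(\theta k)$. As $|u|\lesssim1$ and $|u_s|\lesssim1+|\theta_s|$, the claim follows.

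\emph{Step 4: the derivative of $N$.} For $\varphi_1,\varphi_2\in\cH$, let
\[
B_t(\varphi_1,\varphi_2)=\int\theta\big(\partial_sF_1\,\partial_sF_2+(3+q)F_1F_2\big)dy,\qquad F_i=-\tfrac32f^{5/3}\varphi_i ,
\]
with coefficients taken at time $t$. Then $N=B_t(\varphi,\varphi)$. By \eqref{eq:F} and integration by parts,
\begin{equation}\label{eq:B}
B_t(\varphi(t),u_y)=-\frac34\int u_y(\psi-\rho)\,dy=\frac34\int u\,(\psi-\rho)_s\,ds\qquad\text{if }u_y\in\cH .
\end{equation}
Writing $\varphi^\sigma=\varphi(t+\sigma)$, we have the identity
\[
N(t+\sigma)-N(t)=B_{t+\sigma}(\varphi^\sigma,\varphi^\sigma-\varphi)+B_t(\varphi,\varphi^\sigma-\varphi)+(B_{t+\sigma}-B_t)(\varphi^\sigma,\varphi).
\]
We apply \eqref{eq:B} with $u=v(t+\sigma)-v(t)$, divide by $\sigma$, and let $\sigma\to0$ in $L^1_{\rm loc}(0,T)$. This is allowed because $v\in H^1(0,T;L^2(ds/\omega))$, $\psi-\rho\in L^2(0,T;\cX)$, $\varphi\in L^\infty(0,T;\cH)$, and the coefficients of $B_t$ lie in $H^1(0,T;C[-1,1])$. The result is
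\[
N'=\frac32\int v_t(\psi-\rho)_s\,ds+(\partial_tB_t)(\varphi,\varphi)\in L^1(0,T).
\]
By \eqref{eq:F}, \eqref{eq:mut} and \eqref{eq:rho}, the first term is at most $-cQ+CdY^2$. For the second we use \eqref{eq:psi}, \eqref{eq:Fbound} and \eqref{eq:scale}:
\begin{align*}
|(\partial_tB_t)(\varphi,\varphi)|&\lesssim\int\big(|\psi|+|F|+|F_s|\big)(F^2+F_s^2)\,dy\\
&\lesssim YN+Y^2\int_{|s|\geq s_\lambda}\Lambda\big(|F|+|F_s|\big)dy\lesssim(\lambda N)^{1/2}Y^2\leq dY^2 .
\end{align*}
Thus
\begin{equation}\label{eq:almost}
N'\leq-cQ+CdY^2 .
\end{equation}

\emph{Step 5: the slow mode.} We have $\int\varphi\,dy=V_++V_-$, $|\psi(s)-\psi(0)|^2\leq|s|Q$ and $|\psi(0)|\lesssim Y$. So \eqref{eq:dual} gives
\[
N\lesssim(NQ)^{1/2}+|V_++V_-|\,Y .
\]
Hence $Y^2\lesssim Q+V_+^2+V_-^2$. For small $d$, this and \eqref{eq:almost} prove \eqref{eq:Nprime}.
\end{proof}

\section{Slow motion of the solutions}\label{sec:slow}
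We can now state the main results. They concern the following class of initial data.

\begin{defn}\label{def:data}
Let $K>1$ and $\delta>0$. A droplet is \emph{$(K,\delta)$-admissible} if
\[
K^{-1}\leq\theta\leq K,\qquad \cD+\e\|\varphi\|_\cH^2\leq\delta^2 .
\]
\end{defn}

In the original variables, $\theta^2=h_x^2-2hh_{xx}$, and $\|\varphi\|_\cH^2$ is comparable to $\int(v_x^2+h^2v_{xx}^2)\,dx$. The condition on $\varphi$ is a mild regularity requirement at the scale of the slip length.

\begin{thm}\label{thm:main}
Let $1<n<3$, $\alpha>0$ and $K>1$. There exist $\delta,\e_0,C>0$ such that, for every $\e\in(0,\e_0)$ and every $(K,\delta)$-admissible initial datum, problem \eqref{eq:model}--\eqref{eq:ic} has a unique strong solution defined for all $t\geq0$. It satisfies $C^{-1}\leq\theta\leq C$ and
\begin{equation}\label{eq:slow}
\int_0^1|\dot x_\pm|\,dt+\int_1^\infty|\dot x_\pm|^2\,dt\leq\frac CL .
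\end{equation}
In particular, the contact points move by $o(1)$ in any time $o(L)$.
\end{thm}

Let us fix the constants. By Lemma \ref{lem:ell} and \eqref{eq:GL}, $E(0)$ is bounded in terms of $K$ and $\alpha$. The energy identity \eqref{eq:EI} and the lower bound \eqref{eq:lower} give $\gamma(a(t))\leq E(0)$. Hence there is $K_0\geq K$, depending only on $K$ and $\alpha$, such that
\begin{equation}\label{eq:confine}
K_0^{-1}\leq\app(t)\leq K_0
\end{equation}
as long as the solution exists. We set $K_1=2K_0$, choose $d$ small, put $\delta=d^2$, and take $\e_0$ so small that $L^{-1}\leq d^3$ and $\e\leq\delta^2$. The theorem will follow from the next result.

\begin{prop}\label{prop:boot}
Let a strong solution with $(K,\delta)$-admissible initial datum satisfy \eqref{eq:H} on $[0,T]$. Then
\begin{equation}\label{eq:Nbound}
N(t)\lesssim\min\Big\{\frac{d^4}\e,\ \frac{d^2}t+\frac1L\Big\}\qquad\text{for }t\in(0,T],
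\end{equation}
and at time $T$ we have $D<d^2$ and $K_1^{-1}<\min\theta\leq\max\theta<K_1$.
\end{prop}

By \eqref{eq:Nbound} and Proposition \ref{prop:inner}, at a time $t\leq1$ the scales below $t$ have already relaxed to a traveling wave. We first show that the larger scales are still controlled by the initial datum.

\begin{lem}\label{lem:outer}
Under the assumptions of Proposition \ref{prop:boot}, let $\lambda\in[\e,1]$ and $0\leq t\leq\min\{T,\lambda\}$. Then
\begin{gather}
|\theta(s,t)-\theta(s,0)|\lesssim d\qquad\text{for }|s|\leq s_\lambda,\label{eq:frozen}\\
\int_{|s|\leq s_\lambda}\frac{v^2}\mu(s,t)\,ds\lesssim\delta^2+\frac{d^2t}\lambda .\label{eq:Dout}
\end{gather}
\end{lem}

\begin{proof}
On the set $|s|\leq s_\lambda+1$ we have $g\gtrsim\lambda$, $\omega\simeq1$ and $\int v^2ds\lesssim d^2$. Let $\chi\geq0$ be a bump function of unit width centered at a point $s$ with $|s|\leq s_\lambda$, and let $\bar\xi=\int\chi\xi\,dy/\int\chi\,dy$. Since $\int\chi\xi_t\,dy=-\int\chi_sv\,ds$, we have $|\bar\xi'|\lesssim d/\lambda$. By \eqref{eq:fsmall}, $\theta(s,t)=2\bar\xi(t)^{-2}+O(d)$. This proves \eqref{eq:frozen}.

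Next, let $\zeta$ be a smooth cutoff with $0\leq\zeta\leq1$, equal to one for $|s|\leq s_\lambda$ and to zero for $|s|\geq s_\lambda+1$. Set
\[
b_0=\|\zeta F\|_{L^2(dy)},\qquad b_1=\|\zeta^2F_s\|_{L^2(dy)},\qquad \kappa=d\lambda^{-1/2}.
\]
From $gF=-\frac32f^{5/3}v_s$ we get
\begin{equation}\label{eq:b0}
b_0^2=\frac32\int v\,(\zeta^2f^{5/3}F)_s\,ds\lesssim\kappa(b_0+b_1).
\end{equation}
Moreover,
\[
\frac d{dt}\int\zeta^4kP_s^2\,ds=2\int\zeta^4\varphi P_t\,dy+8\int\zeta^3\zeta_s\,vP_t\,ds+\int\zeta^4k_tP_s^2\,ds .
\]
We substitute $P_t=\frac23f^{5/3}(A+q)F$ and integrate the terms containing $F_{ss}$ by parts. The first term on the right is at most $-\frac89b_1^2+Cb_0b_1$. The second is bounded by
\[
C\int\Big[\zeta^3|v_s||F_s|+\zeta^2|v|\big(|F|+|F_s|\big)\Big]ds\lesssim b_0b_1+\kappa(b_0+b_1).
\]
The third is bounded by $Cd^2\|\zeta^2F\|_\infty\lesssim\kappa(b_0+b_1)$. By \eqref{eq:b0} and Young's inequality the sum is at most $C\kappa^2$, and \eqref{eq:Dout} follows.
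\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boot}]
Insert the bound on $V_\pm$ from \eqref{eq:ED} into \eqref{eq:Nprime}, and absorb $N/L^2$. This gives
\begin{equation}\label{eq:NL}
N'+cY^2\leq CD/L .
\end{equation}
By \eqref{eq:NQ}, $N'+cN+cN^2/d^2\leq C/L$. By \eqref{eq:localbound}, $N\lesssim d^4/\e$ near $t=0$. Comparison for this differential inequality proves \eqref{eq:Nbound}.

\emph{The range of $\theta$.} Take $\lambda=\min\{1,\max\{T,\e\}\}$, so that $\lambda N(T)\lesssim d^2$. If $T\leq1$, then \eqref{eq:frozen} shows that $\theta(s,T)$ is within $Cd$ of $[K_0^{-1},K_0]$ for $|s|\leq s_\lambda$. If $T>1$, then $s_\lambda=0$. In this case \eqref{eq:fsmall} gives $\theta(0,T)=\app+O(d)$, as in \eqref{eq:macro}, and \eqref{eq:confine} leads to the same conclusion. Since $\alpha\in[K^{-1},K]$, Proposition \ref{prop:inner} extends this conclusion to all $s$. For small $d$ we obtain the strict bounds on $\theta$.

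\emph{The dissipation.} Suppose, for a contradiction, that $D(T)=d^2$. If $T\leq\e$, then $\int_0^TY^2dt\lesssim d^2/\e$ by \eqref{eq:NL}, and \eqref{eq:Dprime} gives $D(T)\lesssim\delta^2+d^3$. This is impossible for small $d$.

So $T>\e$. Let $\tau=\frac12\min\{T,1\}$. By \eqref{eq:NL} and \eqref{eq:Nbound}, $\int_{T-\tau}^TY^2dt\lesssim d^2/\tau$. Since $D(T-\tau)\leq D(T)$, inequality \eqref{eq:Dprime} yields
\[
\int_{T-\tau}^TN\,dt\lesssim d^2\int_{T-\tau}^TY\,dt\lesssim d^3 .
\]
As $N'\leq C/L\leq Cd^3$, we deduce that $\tau N(T)\lesssim d^3$, which improves \eqref{eq:Nbound} by a factor $d$. Now take $\lambda=\min\{1,T/\sqrt d\}$. Then
\[
\lambda N(T)\lesssim d^{5/2}.
\]
If $\lambda=1$, then \eqref{eq:V} and \eqref{eq:Din} give $D(T)\lesssim L^{-1}+d^{5/2}$, which is impossible. Otherwise $T=\lambda\sqrt d$, and $\ell\geq\frac12\log(1/d)$ because $T>\e$. We use the first bound in \eqref{eq:V} at time $T$, then \eqref{eq:frozen}, and then the second bound in \eqref{eq:V} at time $0$. The result is
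\[
\ell\,|V_\pm(T)|\lesssim|\Theta(\pm s_\lambda,0)-\alpha^3|+d\lesssim\ell^{1/2}\delta+d .
\]
Adding \eqref{eq:Din} and \eqref{eq:Dout}, we arrive at
\[
d^2=D(T)\lesssim\delta^2+d^{5/2}+\frac{d^2}{\log(1/d)} ,
\]
which is again impossible for small $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $T$ be the supremum of the times up to which the solution exists and satisfies \eqref{eq:H}. Proposition \ref{prop:local} shows that $T>0$. Suppose that $T$ is finite. For fixed $\e$, condition \eqref{eq:H} bounds the local existence time from below, so the solution continues past $T$. Also, \eqref{eq:H} holds at $T$, because $\theta$ and $D$ are continuous and $N$ is lower semicontinuous. By Proposition \ref{prop:boot}, the bounds on $\theta$ and $D$ persist a little longer. So does the bound on $N$, because \eqref{eq:Nbound} and \eqref{eq:localbound} give $N\lesssim d^4/\e$ for a short time after $T$. This contradicts the definition of $T$. Hence \eqref{eq:H} holds for all times.

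For $t\leq1$, inequality \eqref{eq:V} with $\lambda=\max\{t,\e\}$ gives $|V_\pm|\lesssim(1+\log_+(t/\e))^{-1}$. Splitting the integral at $t=\sqrt\e$, we get $\int_0^1|V_\pm|\,dt\lesssim1/L$. Next, the energy identity and the lower bound give
\[
\int_0^\infty D\,dt\lesssim E(0)-\gamma(a_*)\lesssim1 .
\]
Then $\int_1^\infty N\,dt\lesssim1$ by \eqref{eq:NL} and \eqref{eq:Nbound}, and \eqref{eq:ED} completes the proof of \eqref{eq:slow}.
\end{proof}

\subsection{Contact line dynamics}
We now identify the motion on the time scale $L$.

\begin{thm}[Cox--Voinov law]\label{thm:law}
Under the assumptions of Theorem \ref{thm:main}, there are constants $c,C>0$, depending only on $n$, $\alpha$ and $K$, such that the following holds with
\[
\eta_\e(t)=e^{-ct}+L^{-1}e^{-ct/L}.
\]
\begin{itemize}
\item[(i)] For every $t\geq1$,
\[
\big|\pm3L\,\dot x_\pm(t)-\big(\app(t)^3-\alpha^3\big)\big|\leq C\eta_\e(t).
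\]
\item[(ii)] For every $t\geq1$ and $x\in[x_-(t),x_+(t)]$, with $z=(x-x_c)/a$,
\[
\Big|h-\frac{1-z^2}a\Big|+\Big|h_x^3+z^3\Big(\alpha^3+(\app^3-\alpha^3)\frac{\log(1+h/\e)}L\Big)\Big|\leq C\eta_\e(t).
\]
\item[(iii)] If $\bar a$ solves \eqref{eq:ode}, then
\[
\sup_{t\geq0}\big|x_\pm(t)-x_c(0)\mp\bar a(t/L)\big|\leq\frac CL .
\]
\end{itemize}
\end{thm}

\begin{proof}
By \eqref{eq:EI} and \eqref{eq:ED}, $E'\leq-cL^{-1}(E-\gamma(a_*))$. The lower bound \eqref{eq:lower} and \eqref{eq:confine} then give
\[
(\app^3-\alpha^3)^2\lesssim(a-a_*)^2\lesssim E-\gamma(a_*)\lesssim e^{-ct/L}.
\]
For $t\geq1$ we have $N\leq1$ by \eqref{eq:Nbound}, so Proposition \ref{prop:voinov} applies. Since $L$ is large, \eqref{eq:static} implies
\[
V_+^2+V_-^2\lesssim L^{-2}\big(e^{-ct/L}+N\big).
\]
Thus \eqref{eq:Nprime} becomes $N'+cN\leq CL^{-2}e^{-ct/L}$. Integrating from $t=1$ and decreasing $c$, we get
\[
|V_+|+|V_-|+N^{1/2}\lesssim\eta_\e(t).
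\]
Statements (i) and (ii) are now \eqref{eq:static} and \eqref{eq:shape}.

On $[0,1]$, statement (iii) follows from \eqref{eq:slow}. The right hand side of \eqref{eq:ode} is decreasing in $\bar a$, so for $t\geq1$ statement (i) yields
\[
\frac d{dt}\big|a(t)-\bar a(t/L)\big|+|\dot x_c(t)|\lesssim\frac{\eta_\e(t)}L .
\]
Since $\int_1^\infty\eta_\e\,dt\lesssim1$, this proves (iii).
\end{proof}

\section{Conclusions}\label{sec:concl}
Theorems \ref{thm:main} and \ref{thm:law} apply to initial data which do not depend on $\e$ and which are far from equilibrium. To see this, fix any $\theta_*>0$ and any $\chi\in C_c^\infty(-1,1)$ with $0\leq\chi\leq1$ and $\chi(0)=1$. Let $h_0$ be the shape that Lemma \ref{lem:ell} associates with
\[
\theta_0(s)=\alpha+(\theta_*-\alpha)\chi(s/S).
\]
The constant $K$ depends only on $\alpha$ and $\theta_*$, and $\app(0)=\theta_*+O(1/S)$ as in \eqref{eq:macro}. For $\e\leq g(S)$ we have $\cD\leq C/S$, and $\|\varphi_0\|_\cH$ is bounded independently of $\e$. Hence, once $S$ is fixed large enough, $h_0$ is admissible for all small $\e$. Its contact points are initially at rest. The logarithmic profile and the speed in Theorem \ref{thm:law} are therefore created by the evolution.

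For Navier slip, the same conclusion holds for every $h_0$ of mass $4/3$ which is smooth on $[x_-,x_+]$, positive inside, zero at the endpoints with slopes $\mp\alpha$ at $x_\pm$, and such that
\[
K^{-2}\leq(h_0')^2-2h_0h_0''\leq K^2,\qquad \int h_0^3(h_0''')^2\,dx<\delta^2 .
\]
Indeed, the remaining terms in Definition \ref{def:data} are then $O(\e)$.

No symmetry of the droplet is needed. The droplet spreads if $\app(0)>\alpha$ and recedes if $\app(0)<\alpha$, and in both cases the limit equation is \eqref{eq:ode}. This equation does not contain $n$, in agreement with the formal prediction that the slip law does not affect the motion to leading order.

Our constants degenerate as $\alpha\to0$, because the positive lower bound on $\theta$ is used throughout. Tanner's law for $\alpha=0$ would thus need a further argument near the slip length. The mass coordinates are also specific to one dimension, and we leave droplets on a two-dimensional substrate open.

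\end{document}
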